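\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,lmodern}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Dar's conjecture in dimension three]{Dar's conjecture for symmetric convex bodies in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Dar's strengthening of the Brunn--Minkowski inequality for all origin-symmetric convex bodies in $\R^3$, and for origin-symmetric bodies in $\R^n$ sharing $n-3$ orthogonal reflections. For symmetric bodies of equal volume in $\R^3$, we determine the exact minimum of $|K+tL|$ when $|K\cap L|$ is prescribed; it is attained by cylinders. The conjecture for general convex bodies is not settled here.
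\end{abstract}

\maketitle

\section{Introduction}

Throughout, a convex body is a compact convex set with non-empty interior, $|K|$ denotes its volume and $h_K$ its support function. To two convex bodies $K,L\subset\R^n$ we attach their maximal overlap
\[
M(K,L)=\max_{v\in\R^n}|K\cap(L+v)|.
\]
In 1999, Dar \cite{Dar} conjectured that
\begin{equation}\label{eq:Dar}
|K+L|^{1/n}\ \geq\ M(K,L)^{1/n}+\left(\frac{|K|\,|L|}{M(K,L)}\right)^{1/n}.
\end{equation}
When one body fits inside the other, this is the Brunn--Minkowski inequality. In all other cases it is strictly stronger, because the right-hand side increases as the overlap decreases.
\smallskip

Let us say that $(K,L)$ is a \emph{symmetric pair} if both bodies are invariant under a finite group $G$ of linear maps having no non-zero common fixed vector. The main example is $G=\{\pm\mathrm{Id}\}$, that is, two arbitrary origin-symmetric bodies. Our main result settles the conjecture for all such pairs in three dimensions.

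\begin{thm}\label{main}
Every symmetric pair of convex bodies in $\R^3$ satisfies
\begin{equation}\label{eq:main}
|K+L|^{1/3}\ \geq\ |K\cap L|^{1/3}+\left(\frac{|K|\,|L|}{|K\cap L|}\right)^{1/3}.
\end{equation}
In particular, \eqref{eq:Dar} holds for all origin-symmetric convex bodies in $\R^3$.
\end{thm}

\begin{rem}
Let $I$ be a symmetric segment, $B$ a symmetric planar convex body, and $0<a\leq b$. There is equality in \eqref{eq:main} for the cylinders $K=aI\times bB$ and $L=bI\times aB$. Equality is therefore not confined to homothetic bodies.
\end{rem}

Dar verified \eqref{eq:Dar} in a few special cases, such as pairs of ellipsoids. Campi, Gardner and Gronchi \cite{CGG} pointed out that it was open even for symmetric bodies in the plane. The planar case was then proved, without symmetry, by Xi and Leng \cite{XL}. Xi \cite{Xi} recently gave a short proof of it and proposed a conjecture in $\R^3$ as a way towards higher dimensions. These are the closest earlier results. In arbitrary dimension, Milman, Nakamura and Tsuji \cite{MNT} proved $|K+L|\,|K\cap L|\geq|K|\,|L|$ for centered bodies, which corresponds to dropping the first term on the right of \eqref{eq:Dar}.

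In the plane, Dar's conjecture is closely tied to the logarithmic Brunn--Minkowski inequality. A proof of the latter in all dimensions has now appeared \cite{OAI}; see also \cite{LSX}. We do not know how to deduce \eqref{eq:Dar} from it, and we do not use it.
\smallskip

One reason for the interest in \eqref{eq:Dar} is that it is a sharp stability estimate. If $|K|=|L|=1$ and $M=M(K,L)$, it reads
\[
\left|\frac{K+L}{2}\right|^{1/n}\geq\cosh\left(\frac{\log M}{n}\right)\geq1+\frac{(1-M)^2}{2n^2}.
\]
Inequalities of this last form, with smaller constants, go back to Figalli, Maggi and Pratelli \cite{FMP09}; see \cite{Har,KM} and the survey \cite{Bor}. Eldan and Klartag \cite{EK} related the stability of the Brunn--Minkowski inequality to the variance conjecture. Their transport technique for unconditional bodies reappears in the work of Cordero-Erausquin and Gozlan \cite{CEG}, which was the starting point of this note. The variance conjecture and the Kannan--Lov\'asz--Simonovits conjecture, which motivate \cite{CEG}, have since been proved \cite{KL,BKL}. Inequality \eqref{eq:Dar} is an exact question on the Brunn--Minkowski side of this circle of problems.
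\smallskip

For bodies of equal volume our method gives more than \eqref{eq:main}, namely the best possible inequality for every value of the overlap.

\begin{thm}\label{exact}
Let $(K,L)$ be a symmetric pair in $\R^3$ with $|K|=|L|=1$, and let $w=|K\cap L|$. Then
\begin{equation}\label{eq:exact}
|K+tL|\ \geq\ (1+tw)\left(1+\frac{t}{\sqrt w}\right)^2,\qquad\forall t\in[0,1].
\end{equation}
For every $w\in(0,1]$ there is a pair of symmetric cylinders giving equality for all $t$.
\end{thm}

Letting $t\to0$ yields the optimal form, for these bodies, of the quantitative anisotropic isoperimetric inequality of \cite{FMP10}. Write $P_L(K)=\lim_{t\to0^+}(|K+tL|-|K|)/t$.

\begin{cor}\label{Wulff}
Under the assumptions of Theorem \ref{exact},
\[
P_L(K)\ \geq\ w+\frac{2}{\sqrt w}\ \geq\ 3\left(1+\frac{|K\triangle L|^2}{16}\right).
\]
The first inequality is sharp for every $w$, and the constant $16$ cannot be lowered.
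\end{cor}

Theorem \ref{main} also propagates to higher dimensions along directions of reflection.

\begin{cor}\label{higher}
Let $n\geq3$, and let $K,L\subset\R^n$ be origin-symmetric convex bodies, both invariant under the reflections $x_i\mapsto-x_i$ for $4\leq i\leq n$. Then \eqref{eq:Dar} holds.
\end{cor}

These results fall short of the full conjecture. We do not treat general non-symmetric bodies in $\R^3$, nor general symmetric bodies in $\R^n$ for $n\geq4$. Remark \ref{limits} shows where the argument stops.
\smallskip

The proof removes thin parallel layers from $K$ and $L$, in equal proportions, as in the classical arguments of Hadwiger and Ohmann \cite{HO} and of Knothe \cite{Kno}. Such layers always account for enough of $K+L$. The difficulty is to choose their direction so that they also account for enough of $K\cap L$. We show that a suitable direction exists at every stage, by combining two facts. First, by symmetry, the part of $\partial(K\cap L)$ that comes from one of the two bodies is disconnected. Second, the Hessian of the volume of a polytope has only one positive direction, so two separated families of facets cannot both grow when they are pushed outwards. The second fact is a familiar consequence of Minkowski's quadratic inequality, or of the Hodge index theorem.
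\smallskip

Section 2 contains two preliminary observations, one of them topological. Section 3 recalls the variation formulas for polytopes. In Section 4 we find the direction of the layers and deduce a general inequality, Theorem \ref{general}. Theorem \ref{main} and Corollary \ref{higher} are derived from it in Section 5, and Theorem \ref{exact} and Corollary \ref{Wulff} in Section 6.

\section{Some observations about symmetric pairs}

Our inequalities are invariant under volume-preserving linear maps. By averaging a scalar product over $G$, we may therefore assume that $G\subset O(3)$. The barycenter of a $G$-invariant convex body is fixed by $G$, so it is the origin. In particular the origin is an interior point of $K$, $L$ and $K\cap L$.

The symmetry is used in an essential way only through the following lemma.

\begin{lem}\label{topology}
Let $G\subset O(3)$ be a finite group with no non-zero fixed vector. Then the sphere $S^2$ does not contain two disjoint, non-empty, connected, $G$-invariant open sets.
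\end{lem}

\proof
Suppose that $U_1$ and $U_2$ are two such sets. Fix $x\in U_1$ and join it to each point of its orbit by a path in $U_1$. The union $\Gamma$ of the images of these paths under $G$ is a compact, connected, invariant subset of $U_1$. It has more than one point, since $x$ is not fixed.

Let $\Omega$ be the component of $S^2\setminus\Gamma$ containing $U_2$. It is invariant because $U_2$ is, and it is simply connected because $\Gamma$ is connected. By the Riemann mapping theorem, $\Omega$ is conformally a disc. The elements of $G$ act on it conformally or anticonformally, hence as isometries of its hyperbolic metric. A finite group of isometries of the hyperbolic plane fixes a point, for instance the center of the smallest disc containing a given orbit. Thus $G$ fixes a point of $S^2$, which is a contradiction.
\endproof

We also record the shape of the right-hand side of \eqref{eq:Dar}. For $p>0$, set
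\[
D_{n,p}(w)=\left(w^{1/n}+(p/w)^{1/n}\right)^n,\qquad w>0.
\]

\begin{lem}\label{D}
The function $D_{n,p}$ is convex and decreasing on $(0,\sqrt p\,]$, and increasing on $[\sqrt p,\infty)$.
\end{lem}

\proof
One has $D_{n,p}'(w)=(1+s)^{n-1}(1-s)$, where $s=(p/w^2)^{1/n}$. As $w$ increases from $0$ to $\sqrt p$, the number $s$ decreases from $+\infty$ to $1$, so the derivative increases from $-\infty$ to $0$. For $w>\sqrt p$ the derivative is positive.
\endproof

Since $|K\cap L|\leq M(K,L)\leq\sqrt{|K||L|}$, the inequality $|K+L|\geq D_{n,|K||L|}(|K\cap L|)$ implies \eqref{eq:Dar}. We shall always prove it in this form. We will use H\"older's inequality as follows: for non-negative $a,b,c,d$,
\begin{equation}\label{eq:Holder}
(a+b)(c+d)^{n-1}\geq\left((ac^{n-1})^{1/n}+(bd^{n-1})^{1/n}\right)^n.
\end{equation}

\section{Some background on polytopes}

The material of this section is classical; see \cite[Chapters 5 and 7]{Sch}. Polytopes are three-dimensional, convex and compact. For a polytope $P$ and a unit vector $u$, let $A_P(u)$ be the area of the face $P\cap\{\langle x,u\rangle=h_P(u)\}$. It vanishes unless $u$ is a facet normal. The face of $P+tR$ in direction $u$ is the corresponding sum of the faces of $P$ and $R$, so the planar Brunn--Minkowski inequality gives
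\begin{equation}\label{eq:faces}
A_{P+tR}(u)\geq\left(\sqrt{A_P(u)}+t\sqrt{A_R(u)}\right)^2,\qquad t>0.
\end{equation}

Given a finite set $\cO$ of unit vectors and $\ep>0$, we write
\[
P^{\ep}=\{x\in P:\ \langle x,v\rangle\leq h_P(v)-\ep\ \text{ for all }v\in\cO\}.
\]
As $\ep\to0$,
\begin{equation}\label{eq:layer}
|P|-|P^\ep|=\ep\sum_{v\in\cO}A_P(v)+O(\ep^2).
\end{equation}

Now let $W$ be a polytope and $\cN$ the set of its unit outer facet normals. Two distinct elements $u,v\in\cN$ are \emph{adjacent}, written $u\sim v$, if their facets share an edge. For $g\in\R^{\cN}$, put
\[
W(g)=\{x:\ \langle x,v\rangle\leq h_W(v)+g_v\ \text{ for all }v\in\cN\},
\]
and let $f_u(g)$ be the area of the section
\[
F_u(g)=W(g)\cap\{\langle x,u\rangle=h_W(u)+g_u\}.
\]
Thus $f_u(0)=A_W(u)>0$. We do not assume that $W$ is simple.

\begin{lem}\label{variation}
There is a matrix $Q=(Q_{uv})_{u,v\in\cN}$, with $Q_{uv}=0$ whenever $u\neq v$ are not adjacent, such that:
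\begin{enumerate}
\item $f_u(g)=f_u(0)+(Qg)_u+O(|g|^2)$ as $g\to0$;
\item if $\sum_uf_u(0)g_u=0$, then $\langle Qg,g\rangle\leq0$;
\item for every $g$ and $u$, the function $s\mapsto\sqrt{f_u(sg)}$ is concave on the interval where $F_u(sg)$ is non-empty.
\end{enumerate}
\end{lem}

\proof
For $u\sim v$, let $\ell_{uv}$ be the length of the common edge and $\varphi_{uv}$ the angle between $u$ and $v$. Project $F_u(g)$ orthogonally onto $u^\perp$. The line carrying the edge associated with $v$ moves outwards by $(g_v-g_u\cos\varphi_{uv})/\sin\varphi_{uv}$. The plane of a facet that is not adjacent to $u$ meets the polygon $F_u(0)$ in at most one vertex. Such constraints, and the corners between edges, therefore affect the polygon only within distance $O(|g|)$ of its vertices. Hence
\[
f_u(g)=f_u(0)+\sum_{v\sim u}\ell_{uv}\,\frac{g_v-g_u\cos\varphi_{uv}}{\sin\varphi_{uv}}+O(|g|^2).
\]
This defines $Q$ and proves (1).

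For $s$ near $0$ one has $\frac{d}{ds}|W(sg)|=\sum_ug_uf_u(sg)$. Under the assumption of (2), it follows from (1) that
\[
|W(sg)|=|W|+\frac{s^2}{2}\langle Qg,g\rangle+O(|s|^3).
\]
The sets $W(sg)$ are parallel sections of a convex subset of $\R^4$, so $|W(sg)|^{1/3}$ is concave near $s=0$ by the Brunn--Minkowski inequality. This gives (2).

Likewise, the set $\{(x,s):x\in F_u(sg)\}$ is convex, and (3) follows from the planar Brunn--Minkowski inequality.
\endproof

\section{A general inequality for symmetric pairs}

The next lemma is the key step. It produces a facet of $K\cap L$, lying on the boundary of one body, whose area is at least that of the parallel face of the other body.

\begin{lem}\label{facet}
Let $(K,L)$ be a symmetric pair of polytopes in $\R^3$, neither of which contains the other, and let $W=K\cap L$. Then $W$ has a facet normal $u$ satisfying one of the following:
\begin{itemize}
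\item[(i)] $h_W(u)=h_K(u)$ and $A_L(u)\leq A_W(u)\leq A_K(u)$;
\item[(ii)] $h_W(u)=h_L(u)$ and $A_K(u)\leq A_W(u)\leq A_L(u)$.
\end{itemize}
\end{lem}

\proof
Let $\cN$ be the set of facet normals of $W$. Each facet of $W$ lies in a facet of $K$ or of $L$, so $h_W=\min(h_K,h_L)$ on $\cN$. Put
\[
\cN_1=\{u\in\cN:\ h_K(u)<h_L(u)\},\qquad\cN_2=\{u\in\cN:\ h_L(u)<h_K(u)\}.
\]
If $\cN_1$ were empty, then $h_L=h_W$ on $\cN$, and so $L\subset W\subset K$. Hence $\cN_1$ is non-empty, and similarly so is $\cN_2$.

We claim that at least one of $\cN_1,\cN_2$ is disconnected for the adjacency relation. Let $U_i\subset\partial W$ be the union of the relative interiors of the facets with normal in $\cN_i$ and of the relative interiors of the edges shared by two such facets. The sets $U_1$ and $U_2$ are open in $\partial W$, non-empty, disjoint and $G$-invariant. Moreover $U_i$ is connected if $\cN_i$ is. Radial projection is a $G$-equivariant homeomorphism from $\partial W$ onto $S^2$, so the claim follows from Lemma \ref{topology}.

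Assume that $\cN_1$ is disconnected; we shall obtain (i). The other case gives (ii) by exchanging $K$ and $L$. Write $\cN_1=\cN'\cup\cN''$, where the two sets are non-empty and disjoint, and no element of one is adjacent to an element of the other. Define $a\in\R^\cN$ by
\[
a_u=h_L(u)-h_W(u).
\]
It is positive on $\cN_1$ and zero elsewhere. Thus $a=a'+a''$, with $a'$ supported on $\cN'$ and $a''$ on $\cN''$. With $Q$ as in Lemma \ref{variation}, the vector $Qa''$ vanishes on $\cN'$, and $Qa'$ vanishes on $\cN''$.

Suppose that $(Qa)_u>0$ for every $u\in\cN_1$. Then
\[
\langle Qa',a'\rangle=\sum_{u\in\cN'}a_u(Qa)_u>0,\qquad\langle Qa'',a''\rangle=\sum_{u\in\cN''}a_u(Qa)_u>0.
\]
Choose $r>0$ so that $g=a'-ra''$ satisfies $\sum_uf_u(0)g_u=0$. The cross terms vanish, and so
\[
\langle Qg,g\rangle=\langle Qa',a'\rangle+r^2\langle Qa'',a''\rangle>0.
\]
This contradicts Lemma \ref{variation}(2).

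Hence there is $u\in\cN_1$ with $(Qa)_u\leq0$. The polytope $W(a)$ is defined by the inequalities $\langle x,v\rangle\leq h_L(v)$, $v\in\cN$. It therefore contains $L$, and $F_u(a)$ contains the face of $L$ in direction $u$. In particular $F_u(a)$ is non-empty. By parts (1) and (3) of Lemma \ref{variation}, the function $s\mapsto\sqrt{f_u(sa)}$ is concave on $[0,1]$ and has non-positive derivative at $0$. Consequently
\[
A_L(u)\leq f_u(a)\leq f_u(0)=A_W(u).
\]
Finally $h_W(u)=h_K(u)$ and $W\subset K$, so that $A_W(u)\leq A_K(u)$.
\endproof

Removing layers in the directions given by Lemma \ref{facet} reduces a symmetric pair to pairs of cylinders and to nested pairs. The following statement expresses this reduction. Conditions \eqref{eq:a} and \eqref{eq:b} come from cylinders, and condition \eqref{eq:c} from nested pairs.

\begin{thm}\label{general}
Let $(K,L)$ be a symmetric pair of convex bodies in $\R^3$, and let $t>0$. Let $\psi:(0,\infty)\to\R$ be convex and non-increasing. Assume that, for all $y\in(0,1]$,
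\begin{align}
\psi(y|K|)&\leq\left(|K|+\frac{t|L|}{y}\right)(1+t\sqrt y)^2,\label{eq:a}\\
\psi(y|L|)&\leq\left(\frac{|K|}{y}+t|L|\right)(\sqrt y+t)^2,\label{eq:b}
\end{align}
and that
\begin{equation}\label{eq:c}
\psi\big(\min(|K|,|L|)\big)\leq\left(|K|^{1/3}+t|L|^{1/3}\right)^3.
\end{equation}
Then $|K+tL|\geq\psi(|K\cap L|)$.
\end{thm}

\proof
The assumptions on $\psi$ involve $K$ and $L$ only through their volumes. Each body is a Hausdorff limit of $G$-invariant polytopes of the same volume: take convex hulls of finite invariant subsets, and rescale. Both sides of the conclusion are continuous, so we may assume that $K$ and $L$ are polytopes.

Let $-\lambda\leq0$ be a subgradient of $\psi$ at $|K\cap L|$, and put $\phi=\psi(|K\cap L|)+\lambda|K\cap L|$. Then
\begin{equation}\label{eq:tangent}
\psi(w)+\lambda w\geq\phi,\qquad\forall w>0.
\end{equation}
For convex bodies $K',L'$, define
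\[
E(K',L')=|K'+tL'|+\lambda|K'\cap L'|.
\]
We must show that $E(K,L)\geq\phi$. Suppose on the contrary that $E(K,L)<\phi'<\phi$ for some $\phi'$.
\smallskip

We first choose a smallest pair. Let $\mathcal A$ be the finite set of all facet normals of $K$ and $L$. Consider the triples $(K',L',m)$, where $m\in(0,1]$ and $K'\subset K$, $L'\subset L$ are $G$-invariant polytopes with facet normals in $\mathcal A$, such that
\begin{equation}\label{eq:class}
|K'|=m|K|,\qquad|L'|=m|L|,\qquad E(K',L')\leq E(K,L)-(1-m)\phi'.
\end{equation}
The triple $(K,L,1)$ is one of them. Since $E\geq0$, every such triple satisfies $m\geq1-E(K,L)/\phi'>0$. A Hausdorff limit of polytopes with facet normals in $\mathcal A$, if it has non-empty interior, is again such a polytope. By Blaschke's selection theorem and continuity, there is thus a triple $(K_0,L_0,m_0)$ with $m_0$ minimal. By \eqref{eq:class},
\begin{equation}\label{eq:small}
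E(K_0,L_0)<m_0\phi'.
\end{equation}

If one of $K_0,L_0$ contained the other, then the Brunn--Minkowski inequality, \eqref{eq:c} and \eqref{eq:tangent} would give
\[
E(K_0,L_0)\geq m_0\left[\left(|K|^{1/3}+t|L|^{1/3}\right)^3+\lambda\min(|K|,|L|)\right]\geq m_0\phi,
\]
contrary to \eqref{eq:small}. So Lemma \ref{facet} applies to $(K_0,L_0)$. Let $W_0=K_0\cap L_0$, let $u\in\mathcal A$ be the normal given by the lemma, and set
\[
A=A_{K_0}(u),\qquad B=A_{L_0}(u),\qquad C=A_{W_0}(u)>0.
\]
Let $\cO\subset\mathcal A$ be the $G$-orbit of $u$, and $q$ its cardinality. These areas and the support values are constant along $\cO$.
\smallskip

We now remove layers in the directions of $\cO$. For small $\delta>0$, define $\ep,\ep'>0$ by
\[
|K_0^{\ep}|=(m_0-\delta)|K|,\qquad|L_0^{\ep'}|=(m_0-\delta)|L|.
\]
The polytopes $K_1=K_0^\ep$ and $L_1=L_0^{\ep'}$ are $G$-invariant and have their facet normals in $\mathcal A$. Both $\ep$ and $\ep'$ tend to $0$ with $\delta$, and \eqref{eq:layer} gives
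\begin{equation}\label{eq:rates}
\frac{q\ep}{\delta}\longrightarrow\frac{|K|}{A},\qquad\frac{q\ep'}{\delta}\longrightarrow\frac{|L|}{B},
\end{equation}
where a limit is $+\infty$ if its denominator vanishes. By additivity of support functions,
\[
K_1+tL_1\subset(K_0+tL_0)^{\ep+t\ep'}.
\]
Hence, by \eqref{eq:layer} and \eqref{eq:faces},
\begin{equation}\label{eq:sumloss}
|K_0+tL_0|-|K_1+tL_1|\geq(1-o(1))\,q(\ep+t\ep')\big(\sqrt A+t\sqrt B\big)^2.
\end{equation}
Here $\sqrt A+t\sqrt B>0$, because $\max(A,B)\geq C$. We claim that
\begin{equation}\label{eq:claim}
\Lambda:=\liminf_{\delta\to0}\frac{E(K_0,L_0)-E(K_1,L_1)}{\delta}\geq\phi.
\end{equation}

If $A=0$ or $B=0$, then \eqref{eq:rates} and \eqref{eq:sumloss} give $\Lambda=+\infty$, since $K_1\cap L_1\subset W_0$. So assume that $A,B>0$.

In case (i) of Lemma \ref{facet}, we have $h_{W_0}=h_{K_0}$ on $\cO$, and so $K_1\cap L_1\subset W_0^{\ep}$. The intersection therefore loses a volume at least $(1-o(1))q\ep C$, where $C\geq B$. With $y=B/A\in(0,1]$, we obtain
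\begin{align*}
\Lambda&\geq\left(\frac{|K|}{A}+\frac{t|L|}{B}\right)\big(\sqrt A+t\sqrt B\big)^2+\lambda\frac{|K|\,C}{A}\\
&\geq\left(|K|+\frac{t|L|}{y}\right)(1+t\sqrt y)^2+\lambda y|K|\ \geq\ \phi,
\end{align*}
by \eqref{eq:a} and \eqref{eq:tangent}.

In case (ii), we have $K_1\cap L_1\subset W_0^{\ep'}$ and $C\geq A$. With $y=A/B\in(0,1]$, the same computation gives
\[
\Lambda\geq\left(\frac{|K|}{y}+t|L|\right)(\sqrt y+t)^2+\lambda y|L|\ \geq\ \phi,
\]
by \eqref{eq:b} and \eqref{eq:tangent}. This proves \eqref{eq:claim}.

Since $\phi>\phi'$, for $\delta$ small enough we have $E(K_1,L_1)\leq E(K_0,L_0)-\delta\phi'$. The triple $(K_1,L_1,m_0-\delta)$ then satisfies \eqref{eq:class}, contradicting the minimality of $m_0$.
\endproof

\begin{rem}\label{limits}
Lemma \ref{facet} needs both the symmetry and the dimension. It fails for a tetrahedron and a generic small translate of it. In $\R^4$ it fails for $K=P\times2P$ and $L=2P\times P$, where $P$ is a symmetric polygon. In the latter example the two families of facets form two linked rings, and both are connected.
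\end{rem}

\section{Dar's inequality}

\proof[Proof of Theorem \ref{main}]
Let $p=|K||L|$. We apply Theorem \ref{general} with $t=1$ and
\[
\psi(w)=D_{3,p}\big(\min(w,\sqrt p)\big).
\]
By Lemma \ref{D}, this function is convex and non-increasing, and $\psi\leq D_{3,p}$. By \eqref{eq:Holder},
\[
\left(|K|+\frac{|L|}{y}\right)(1+\sqrt y)^2\geq\left((y|K|)^{1/3}+\Big(\frac{|L|}{y}\Big)^{1/3}\right)^3=D_{3,p}(y|K|).
\]
This gives \eqref{eq:a}, and \eqref{eq:b} follows by exchanging $K$ and $L$. Condition \eqref{eq:c} holds with equality. As $|K\cap L|\leq\sqrt p$, the conclusion of Theorem \ref{general} is \eqref{eq:main}.
\endproof

\proof[Proof of Corollary \ref{higher}]
We prove $|K+L|\geq D_{n,p}(|K\cap L|)$, where $p=|K||L|$, by induction on $n$. The case $n=3$ is Theorem \ref{main}. The inductive step is Knothe's argument in the last coordinate.

Let $n\geq4$. For $s\geq0$, let $K_s=\{x\in\R^{n-1}:(x,s)\in K\}$, and define $L_s$ in the same way. These sections have the symmetries required in dimension $n-1$. They decrease with $s$, by convexity and the reflection in $x_n$. For $m\in[0,1)$, define $\alpha=\alpha(m)$ and $\beta=\beta(m)$ by
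\[
2\int_0^{\alpha}|K_s|\,ds=m|K|,\qquad2\int_0^{\beta}|L_s|\,ds=m|L|.
\]
Then $\alpha$ and $\beta$ are increasing functions of class $\mathcal C^1$, and $K_\alpha$, $L_\beta$ are convex bodies. Put
\[
a=2\alpha'=\frac{|K|}{|K_\alpha|},\qquad b=2\beta'=\frac{|L|}{|L_\beta|},\qquad\omega=\min(a,b)\,|K_\alpha\cap L_\beta|.
\]
Note that $0<\omega\leq\min(|K|,|L|)\leq\sqrt p$.

The section of $K+L$ at height $\alpha+\beta$ contains $K_\alpha+L_\beta$. Because the sections decrease, the section of $K\cap L$ at height $\min(\alpha,\beta)$ contains $K_\alpha\cap L_\beta$. Also, $\min(\alpha,\beta)$ is locally Lipschitz, with derivative at least $\min(\alpha',\beta')$ almost everywhere. Therefore
\[
|K+L|\geq\int_0^1(a+b)\,|K_\alpha+L_\beta|\,dm,\qquad|K\cap L|\geq\int_0^1\omega\,dm.
\]

Write $w=|K_\alpha\cap L_\beta|$ and $z=|K_\alpha||L_\beta|/w$, so that $abwz=p$. The induction hypothesis and \eqref{eq:Holder} give
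\begin{align*}
(a+b)\,|K_\alpha+L_\beta|&\geq(a+b)\left(w^{\frac1{n-1}}+z^{\frac1{n-1}}\right)^{n-1}\\
&\geq\left(\big(\min(a,b)\,w\big)^{1/n}+\big(\max(a,b)\,z\big)^{1/n}\right)^n=D_{n,p}(\omega).
\end{align*}
By Lemma \ref{D} and Jensen's inequality,
\[
|K+L|\geq\int_0^1D_{n,p}(\omega)\,dm\geq D_{n,p}\left(\int_0^1\omega\,dm\right)\geq D_{n,p}(|K\cap L|).\qedhere
\]
\endproof

\section{Stability estimates}

\proof[Proof of Theorem \ref{exact}]
Fix $t\in(0,1]$. Define $\psi(y)=(1+ty)(1+t/\sqrt y)^2$ for $0<y\leq1$, and $\psi(y)=(1+t)^3$ for $y\geq1$. On $(0,1]$,
\[
-\psi'(y)=t\left(1+\frac{t}{\sqrt y}\right)\left(y^{-3/2}-1\right),
\]
which is non-negative, decreasing, and zero at $y=1$. So $\psi$ is convex and non-increasing.

Since $|K|=|L|=1$, conditions \eqref{eq:b} and \eqref{eq:c} hold with equality. For \eqref{eq:a}, put $r=\sqrt y\leq1$ and expand:
\[
\left(1+\frac{t}{r^2}\right)(1+tr)^2-(1+tr^2)\left(1+\frac tr\right)^2=t(1-t)\left(\frac1r-r\right)\left(\frac1r+r-2\right)\geq0.
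\]
Theorem \ref{general} now gives \eqref{eq:exact}.

For the sharpness, let $B$ be a symmetric planar convex body of area $1$, and let
\[
K=\left[-\tfrac12,\tfrac12\right]\times B,\qquad L=\left[-\tfrac w2,\tfrac w2\right]\times w^{-1/2}B.
\]
Then $|K|=|L|=1$, $|K\cap L|=w$, and $|K+tL|=(1+tw)(1+t/\sqrt w)^2$.
\endproof

\proof[Proof of Corollary \ref{Wulff}]
Both sides of \eqref{eq:exact} equal $1$ at $t=0$. Comparing their derivatives there gives $P_L(K)\geq w+2/\sqrt w$, with equality for the cylinders above.

Put $x=1-w=|K\triangle L|/2$. The Taylor series of $(1-x)^{-1/2}$ has positive coefficients, so
\[
w+\frac{2}{\sqrt w}\geq1-x+2\left(1+\frac x2+\frac{3x^2}{8}\right)=3\left(1+\frac{x^2}{4}\right).
\]
This is the second inequality. Its two sides differ by $O(x^3)$ as $x\to0$, so the same cylinders show that $16$ is optimal.
\endproof

\begin{thebibliography}{99}

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

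\bibitem{Bor} K. J. B\"or\"oczky, \emph{The logarithmic Minkowski conjecture and the $L_p$-Minkowski problem}, arXiv:2210.00194.

\bibitem{CGG} S. Campi, R. J. Gardner and P. Gronchi, \emph{Intersections of dilatates of convex bodies}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1193--1210.

\bibitem{CEG} D. Cordero-Erausquin and N. Gozlan, \emph{Transport proofs of weighted Poincar\'e inequalities for log-concave distributions}, arXiv:1407.3217.

\bibitem{Dar} S. Dar, \emph{A Brunn--Minkowski-type inequality}, Geom. Dedicata \textbf{77} (1999), 1--9.

\bibitem{EK} R. Eldan and B. Klartag, \emph{Dimensionality and the stability of the Brunn--Minkowski inequality}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{13} (2014), 975--1007.

\bibitem{FMP09} A. Figalli, F. Maggi and A. Pratelli, \emph{A refined Brunn--Minkowski inequality for convex sets}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 2511--2519.

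\bibitem{FMP10} A. Figalli, F. Maggi and A. Pratelli, \emph{A mass transportation approach to quantitative isoperimetric inequalities}, Invent. Math. \textbf{182} (2010), 167--211.

\bibitem{HO} H. Hadwiger and D. Ohmann, \emph{Brunn--Minkowskischer Satz und Isoperimetrie}, Math. Z. \textbf{66} (1956), 1--8.

\bibitem{Har} D. Harutyunyan, \emph{Quantitative anisotropic isoperimetric and Brunn--Minkowski inequalities for convex sets with improved defect estimates}, arXiv:1604.04302.

\bibitem{KL} B. Klartag and J. Lehec, \emph{Thin-shell bounds via parallel coupling}, preprint, 2025.

\bibitem{Kno} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. \textbf{4} (1957), 39--52.

\bibitem{KM} A. V. Kolesnikov and E. Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. \textbf{277} (2022).

\bibitem{LSX} Y. Liu, Q. Sun and G. Xiong, \emph{The centered logarithmic Brunn--Minkowski inequality}, arXiv:2610.10152.

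\bibitem{MNT} E. Milman, S. Nakamura and H. Tsuji, \emph{The Gaussian conjugate Rogers--Shephard inequality}, preprint, 2025.

\bibitem{OAI} OpenAI, \emph{The logarithmic Brunn--Minkowski conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second expanded edition, Cambridge University Press, 2014.

\bibitem{Xi} D. Xi, \emph{A very short unified proof of Dar's conjecture and log-Brunn--Minkowski in the plane}, arXiv:2609.08495.

\bibitem{XL} D. Xi and G. Leng, \emph{Dar's conjecture and the log-Brunn--Minkowski inequality}, J. Differential Geom. \textbf{103} (2016), 145--189.

\end{thebibliography}

\end{document}
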